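\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\VP}{\mathsf{VP}}
\newcommand{\VNP}{\mathsf{VNP}}
\newcommand{\VBP}{\mathsf{VBP}}
\newcommand{\VPSPACE}{\mathsf{VPSPACE}}
\newcommand{\dc}{\overline{\operatorname{dc}}}
\newcommand{\price}{\operatorname{price}}
\newcommand{\ml}{\operatorname{ml}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
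\newcommand{\vx}{\mathbf{x}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vt}{\mathbf{t}}
\newcommand{\va}{\mathbf{a}}

\title{Unconditional Succinct Hitting Sets for Determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an unconditional natural-proofs barrier for general algebraic circuits. It applies to all \emph{determinantal} natural proofs, that is, to equations in $\VBP$ or its closure. These include every rank method of polynomial size, linear or not.

Consider polynomials of degree $D$ in $n$ variables, with $N=\binom{n+D}{n}$ coefficients, where $n\to\infty$ and $D/n\to\infty$. We show that circuits of size $N^{o(1)}$ form a hitting set for determinants of size $N^{\omega(1)}$. Hence no determinantal natural proof establishes a lower bound of $N^{\varepsilon}$, for any $\varepsilon>0$. When $n$ grows slowly with $D$, circuits of size $D^3$ suffice. In that range, $\VP$-succinct hitting sets for $\VBP$ exist, and determinantal natural proofs give no super-polynomial lower bound.

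On the way, we construct a $\VP$-explicit polynomial map of super-polynomial stretch that has no annihilator in $\VBP$. The hardness we need comes from the Euclidean pricing theorem, which underlies the recent super-polynomial lower bounds for algebraic circuits.
\end{abstract}

\section{Introduction}

Razborov and Rudich~\cite{RR97} explained the difficulty of boolean circuit lower bounds by showing that, under cryptographic assumptions, small circuits look random to every efficient test. In the algebraic world the customary test is more specific. One builds a matrix out of the coefficients of a polynomial, and shows that its rank is deficient whenever the polynomial is easy. Partial derivatives, shifted partial derivatives and coefficient matrices are all used in this way. In this paper we show, with no hardness assumption, that small circuits of large degree look generic to every such test.

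\subsection*{Algebraic Natural Proofs}

Let $\cP_{n,D}$ be the space of polynomials in $\C[x_1,\ldots,x_n]$ of degree at most $D$, and let $N=\binom{n+D}{n}$ be its dimension. An \emph{equation} for a subset of $\cP_{n,D}$ is a nonzero polynomial in the $N$ coefficients that vanishes on the subset. Following Forbes, Shpilka and Volk~\cite{FSV18}, and Grochow, Kumar, Saks and Saraf~\cite{GKSS17}, a family of equations that belongs to a class $\cD$ (with $N$ as the size parameter) is a \emph{$\cD$-natural proof}.

These works observed that almost all lower bounds known at the time were natural, and that the equations were typically minors of matrices of size $\mathrm{poly}(N)$. Such equations lie in $\VBP$, the class of polynomial-size determinants, or equivalently of polynomial-size algebraic branching programs (ABPs). We call $\VBP$-natural proofs \emph{determinantal}.

\subsection*{Succinct Hitting Sets}

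A set of easy polynomials has no equation in $\cD$ exactly when its coefficient vectors form a hitting set for $\cD$, which is then called \emph{succinct}. Succinct hitting sets were constructed in~\cite{FSV18} for several weak classes, such as sparse polynomials and depth-three circuits of bounded top fan-in. None of these classes contains the determinant.

Other results limit natural proofs in different senses. Efremenko, Garg, Oliveira and Wigderson~\cite{EGOW18} gave unconditional barriers for linear rank methods for tensor rank and Waring rank. Kumar, Ramya, Saptharishi and Tengse~\cite{KRST22} showed that $\VNP$ has no efficient equations if the permanent is exponentially hard. In the boolean setting, Loff, Sherif, Talebanfard and Ugazio~\cite{LSTU26} gave an unconditional barrier for switching-lemma arguments.

Our starting point is the work of Chatterjee and Tengse~\cite{CT23}. They proved that explicit polynomial maps have annihilators in $\VPSPACE$. Assuming GRH, they deduced that $\VP$-succinct hitting sets for $\VP$ imply either $\VP\neq\VNP$ or strong threshold circuit lower bounds. They also isolated a weaker object, a \emph{cryptographic} generator, which has a fixed polynomial size and hits tests of every polynomial size. Andrews and Forbes~\cite{AF22} and Andrews~\cite{A25} give generators of this kind against constant-depth circuits, and~\cite{A25} gives conditional ones against formulas and ABPs.

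Proofs of $\VP\neq\VNP$ have since been announced~\cite{Cla26,OAI26}. This leaves the question behind~\cite{CT23}: do these hitting sets exist?

\subsection{Our contributions}

Write $\dc(A)$ for the border determinantal complexity of $A$ (Definition~\ref{def:dc}). It is at most the number of vertices in any ABP for $A$. We work over $\C$, and logarithms are to base $2$.

\subsubsection*{Succinct Hitting Sets for Determinants}

\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $c>0$ for which the following holds. Let $D\ge n\ge1$, let $N=\binom{n+D}{n}$, and let $k$ be an integer with
\[
  1\le k\le c\cdot\min\left\{(\log (D/n))^{1/3},\ (\log\log N)^{1/2}\right\}.
\]
For every $s\ge N^{1/k}$ there is a polynomial $\cG(\vx,\vz)$, with $\deg_{\vx}\cG\le D$ and $\deg_{\vz}\cG\le s$, such that:
\begin{enumerate}
\item $\cG$ has a circuit of size at most $sD^2$ and depth $O(k^2)$;
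\item every nonzero polynomial $A$ on $\cP_{n,D}$ with $\dc(A)\le s^k$ is nonzero at $\cG(\vx,\va)$ for some $\va$.
\end{enumerate}
In particular, every equation for circuits of size $sD^2$ has $\dc(A)>s^k$.
\end{theorem}

The first consequence covers the usual setting in which the degree is a polynomial in $n$, such as $D=n^2$.

\begin{corollary}[No determinantal proofs of exponential lower bounds]\label{cor:exp}
Suppose that $n\to\infty$ and $D/n\to\infty$. Then circuits of size $N^{o(1)}$ form a hitting set for determinants of size $N^{\omega(1)}$. For $D=n^2$ and fixed $\varepsilon>0$, every equation for circuits of size $N^{\varepsilon}$ has $\dc(A)\ge N^{\Omega(\varepsilon(\log n)^{1/3})}$.
\end{corollary}

With fewer variables, the hitting set has polynomial-size circuits. Here families are indexed by their degree $D$. Note that $N=D^{\omega(1)}$ as soon as $n$ grows, so most polynomials in $\cP_{n,D}$ require super-polynomial size.

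\begin{corollary}[$\VP$-succinct hitting sets for $\VBP$]\label{cor:poly}
Suppose that $n=n(D)\to\infty$ and $n=o(\sqrt{\log\log D})$. Then every equation for the polynomials in $\cP_{n,D}$ of circuit size at most $D^3$ has $\dc(A)\ge N^{\omega(1)}$.
\end{corollary}

For rank methods, the theorem says that small circuits attain the maximum rank \emph{exactly}.

\begin{corollary}[Rank methods]\label{cor:rank}
In the setting of Theorem~\ref{thm:main}, let $w\le s^{k/6}$ be a positive integer. Let $M$ be a matrix whose entries are polynomials on $\cP_{n,D}$ with ABPs of size at most $w$. Then some $P\in\cP_{n,D}$ of circuit size at most $sD^2$ satisfies
\[
  \rank M(P)\ \ge\ \min\Big\{w,\ \max_{Q\in\cP_{n,D}}\rank M(Q)\Big\}.
\]
\end{corollary}

\begin{remark}
We record the scope of these statements.
\begin{enumerate}
\item To our knowledge, these are the first unconditional succinct hitting sets for a class that contains the determinant. The one deep result we import is the Euclidean pricing theorem (Theorem~\ref{thm:price}), which has so far appeared in preprints.
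\item The bound on $\dc(A)$ does not come from the degree of $A$. When $N$ is at least a suitable power of $sD$, equations of degree $(sD)^{O(1)}$ exist~\cite{CT23}.
\item For fixed $C\ge1$ and $\varepsilon>0$ we may take $k=\lceil 2C/\varepsilon\rceil$ and $s=N^{\varepsilon/2}$. So in the setting of Corollary~\ref{cor:exp}, circuits of size $N^{\varepsilon}$ and \emph{constant} depth already hit determinants of size $N^C$.
\item We do not rule out $\VP$-natural proofs. For $D=\mathrm{poly}(n)$ our circuits have size $N^{o(1)}$, not $\mathrm{poly}(n)$. The multilinear and low-degree settings are not covered.
\end{enumerate}
\end{remark}

\subsubsection*{Annihilators of explicit polynomial maps}

As in~\cite{CT23}, a circuit $C(\vz,\mathbf{y})$ \emph{encodes} a polynomial map $H(\vz)$ if every coordinate of $H$ is obtained by setting $\mathbf{y}$ to constants. An \emph{annihilator} of $H$ is a nonzero polynomial $A$ with $A\circ H\equiv0$. The next theorem shows that the $\VPSPACE$ upper bound of~\cite{CT23} cannot be lowered to $\VBP$, even when the stretch is super-polynomial.

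\begin{theorem}[Lower bound for annihilators]\label{thm:ann}
There is a constant $c'>0$ such that, for all large $n$ and all $N\le n^{c'\sqrt{\log\log n}}$, there is a map $H:\C^n\to\C^N$ of degree at most $\log n$ with the following properties. It is encoded by a circuit of size and degree at most $n$, and every annihilator $A$ of $H$ has $\dc(A)>n^{c'\sqrt{\log\log n}}$.
\end{theorem}

Thus one generator of linear size hits ABPs of every polynomial size. The generator is a circuit and the tests are ABPs, so this is weaker than the cryptographic notion of~\cite{CT23}, which places the generator inside the class that it hits.

\subsection{Proof Overview}

\paragraph{A generator with small circuits.}
The Kabanets--Impagliazzo generator~\cite{KI04} evaluates a hard polynomial $f$, and so it normally costs more than the tests it fools. Against ABPs we can avoid this, by choosing $f$ to be easy for circuits and hard for ABPs. We take the contraction of a tensor network on a tree of height $h$, with bond dimension $m$. It has circuits of size $O(3^hm^4)$, and the pricing theorem shows that its ABPs need size $m^{\Omega(\sqrt h)}$. This step is a direct application of the method of OpenAI, as presented by Raz~\cite{Raz26}, and we claim no novelty for it. An annihilator of the generator yields a polynomial with $f$ as a root. Lagrange inversion extracts the root without leaving the ABP model, as in~\cite{BKRRSS25} (see also~\cite{ST21}).

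\paragraph{Making the generator succinct.}
A generator whose outputs are individually easy is not yet succinct. We need the outputs to be the evaluation vector of a single easy polynomial. Suppose we want individual degree less than $\ell$, so that the evaluation points form a grid of side $\ell$. If we interpolate the inputs of $f$ over this grid and then apply $f$, the degree grows by a factor of $d=\deg f$. The result has far more coefficients than we control, and an equation is free to read the others.

We therefore control only a small cell of the grid at a time. In one variable, a cell of $\ell/d$ points can be handled within the degree bound. To handle the next cell without disturbing the first, we multiply by a polynomial that vanishes on the first. This uses up some degree, so the next cell is slightly smaller. The cells shrink geometrically, and about $d\ln\ell$ of them exhaust the line. In $n$ variables we take products of these cells. The contribution of each cell spills over to others, but the spill is triangular, and hitting sets can be added along a triangular decomposition. The overhead is about $(d\ln\ell)^n$, which is $(\ell^n)^{o(1)}$ when $d=\ell^{o(1)}$.

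\subsection{Open directions}

\begin{itemize}
\item Does Corollary~\ref{cor:exp} hold for equations in $\VP$? By depth reduction~\cite{VSBR83}, it would be enough to hit determinants of size $N^{\omega(\log N)}$. Our method cannot do this, since it rests on the gap between circuits and ABPs.
\item Can the generator in Theorem~\ref{thm:ann} be encoded by polynomial-size formulas, even for $N=2n$?
\item Do multilinear polynomials of circuit size $2^{o(n)}$ hit determinants of size $2^{O(n)}$?
\end{itemize}

\subsection{Organisation of the paper}

Section~\ref{sec:prelim} collects definitions and the imported results. Section~\ref{sec:ann} constructs the generator and proves Theorem~\ref{thm:ann}. Section~\ref{sec:succinct} makes it succinct, and proves Theorem~\ref{thm:main} and its corollaries.

\section{Preliminaries}\label{sec:prelim}

\subsubsection*{Models of Algebraic Computation}

Circuits have sum and product gates of unbounded fan-in, and may use arbitrary complex constants. Their size is the number of wires. An ABP is a directed acyclic graph with a source and a sink, whose edges are labelled by affine forms. It computes the sum, over all source--sink paths, of the product of the labels. Its size is the number of edges, and we may assume that it has at most one more vertex than it has edges.

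ABP sizes add under sums and products. Substituting ABPs for edge labels multiplies the sizes. An ABP with $w$ vertices can be written as a $w\times w$ determinant of affine forms~\cite{V79}. Conversely, such a determinant has an ABP of size $O(w^4)$~\cite{MV97}.

\begin{definition}[Border determinantal complexity]\label{def:dc}
Let $U$ be a finite-dimensional complex vector space. Inside the space of polynomials on $U$ of degree at most $w$, let $\cD_w(U)$ be the Zariski closure of the set of $w\times w$ determinants of affine functions. We define $\dc(A)$ to be the least $w\geq 1$ with $A\in\cD_w(U)$.
\end{definition}

We have $\cD_w\subseteq\cD_{w+1}$. If $L:U'\to U$ is affine and $A\in\cD_w(U)$, then $A\circ L\in\cD_w(U')$, because $A\mapsto A\circ L$ is linear and takes determinants to determinants.

\subsection{Operations on hitting sets}

\begin{definition}
A set $\cH\subseteq U$ is \emph{$w$-hitting for $U$} if no nonzero element of $\cD_w(U)$ vanishes on $\cH$.
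\end{definition}

\begin{lemma}\label{lem:ops}
The following hold for every $w$.
\begin{enumerate}
\item If $\cH$ is $w$-hitting for $U$ and $L$ is a linear map on $U$, then $L(\cH)$ is $w$-hitting for $L(U)$.
\item Let $0=U_0\subseteq\cdots\subseteq U_R$. Suppose that, for each $r$, the image of $\cH_r\subseteq U_r$ is $w$-hitting for $U_r/U_{r-1}$. Then the sumset $\cH_1+\cdots+\cH_R$ is $w$-hitting for $U_R$.
\item If $\cH_r$ is $w$-hitting for a subspace $W_r$ for each $r$, then $\sum_r\cH_r$ is $w$-hitting for $\sum_rW_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), if $A\in\cD_w(L(U))$ vanishes on $L(\cH)$, then $A\circ L=0$, and so $A=0$.

For (2), we may assume by induction that $\cH'=\cH_1+\cdots+\cH_{R-1}$ is $w$-hitting for $U_{R-1}$. Let $A\in\cD_w(U_R)$ vanish on $\cH'+\cH_R$. For each $p\in\cH_R$, the polynomial $u\mapsto A(u+p)$ on $U_{R-1}$ vanishes on $\cH'$, and is therefore zero. So $A$ vanishes on $U_{R-1}+\cH_R$. Choose a linear section $\sigma:U_R/U_{R-1}\to U_R$. For each $u\in U_{R-1}$, the polynomial $q\mapsto A(u+\sigma(q))$ vanishes on the image of $\cH_R$, and is therefore zero. Hence $A=0$.

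For (3), take $U_r=W_1+\cdots+W_r$. The map $W_r\to U_r/U_{r-1}$ is onto, so (1) and (2) apply.
\end{proof}

\subsection{Euclidean prices}

A \emph{placed tensor} is a complex tensor in which every index has been assigned a point of $\R^e$, called its \emph{site}. Indices at the same site are regarded as one joint index, and an index with only one value may be added or deleted. A \emph{wire} of dimension $q$ is the $q\times q$ identity matrix. For a finite set $Y\subseteq\R^e$, let
\[
  \delta(Y)=\sqrt{2\pi}\cdot\mathbb{E}\Big[\max_{y\in Y}\langle g,y\rangle\Big],
\]
where $g$ is a standard Gaussian vector. The following theorem is due to OpenAI. We use the statement in \cite[Definition 4.6 and Theorem 2]{Raz26}, where the original references may be found.

\begin{theorem}[Euclidean pricing]\label{thm:price}
For every $e\ge1$ there is a function $\price$ from placed tensors to $\R_{\ge0}\cup\{-\infty\}$, equal to $-\infty$ exactly on zero tensors, with the following properties.
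\begin{enumerate}
\item[(P1)] $\price(T\otimes T')=\price(T)+\price(T')$, where all indices keep their sites.
\item[(P2)] Applying a linear map at each site does not increase the price.
\item[(P3)] A wire of dimension $q$ between sites $y$ and $y'$ has price $\|y-y'\|\log q$.
\item[(P4)] If $T_1,\ldots,T_r$ have the same format and placement, and $Y$ is their set of sites, then
$\price(\sum_iT_i)\le\max_i\price(T_i)+\delta(Y)\log r$.
\item[(P5)] For a fixed format and placement and any $b\in\R$, the set $\{T:\price(T)\le b\}$ is Zariski closed.
\end{enumerate}
\end{theorem}

\subsection{Lagrange inversion}

We write $[u^j]g$ for the coefficient of $u^j$ in $g$. The next formula is classical. See~\cite{BKRRSS25} for its use in factoring.

\begin{lemma}\label{lem:lagrange}
Let $F\in\C[X,u]$ satisfy $F(0,0)=\partial_uF(0,0)=0$, where $X$ is a tuple of variables. Suppose that $\varphi\in\C[X]$ satisfies $\varphi(0)=0$ and $\varphi=F(X,\varphi)$. Then, for every $d\ge1$, the polynomials $\varphi$ and
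\[
  \sum_{r=1}^{2d-1}\frac1r\,[u^{r-1}]F(X,u)^r
\]
agree in all terms of degree at most $d$.
\end{lemma}
\begin{proof}
By Lagrange inversion over the ring $\C[X]$, the series $\Phi=\sum_{r\ge1}\frac{t^r}{r}[u^{r-1}]F^r$ satisfies $\Phi=tF(X,\Phi)$. Give $u$ weight $1$ and each variable of $X$ weight $2$. Every monomial of $F$ has weight at least $2$, so every monomial of $[u^{r-1}]F^r$ has degree at least $(r+1)/2$. We may therefore set $t=1$, and obtain a solution in $\C[[X]]$ of $\Phi=F(X,\Phi)$ with no constant term. Such a solution is unique because $\partial_uF(0,0)=0$, so it equals $\varphi$. The terms with $r\ge2d$ have degree greater than $d$.
\end{proof}

\section{Lower Bounds for Annihilators}\label{sec:ann}

\subsection{The tree polynomial}

Let $(V,E)$ be the complete ternary tree of height $h\ge1$. It has $d=(3^{h+1}-1)/2$ vertices and $e=d-1$ edges. Let $E(v)$ be the set of edges at $v$. For an integer $m\ge2$, give each vertex $v$ a block $X_v$ of at most $m^4$ variables, indexed by $[m]^{E(v)}$. Define
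\[
  f(X)=f_{h,m}(X)=\sum_{\alpha\in[m]^E}\ \prod_{v\in V}X_{v,\alpha|_{E(v)}}.
\]
This polynomial has degree $d$. Summing out the edges from the leaves upwards gives a circuit of size $O(dm^4)$ and depth $O(h)$.

For a polynomial $g(X)$, let $\ml(g)$ be the part of $g$ that has degree exactly one in every block. We view it as a tensor with $2e$ indices, one for each pair $(v,\eta)$ with $\eta\in E(v)$. In this view, $f=\ml(f)$ is the tensor product of $e$ wires of dimension $m$.

We need the following standard fact about trees.

\begin{lemma}\label{lem:cut}
Every ordering of $V$ has a prefix $S$ with at least $h$ edges between $S$ and $V\setminus S$.
\end{lemma}
\begin{proof}
For $h=1$ this follows from connectivity. Let $h\ge2$. By induction, for each of the three subtrees below the root, some prefix cuts at least $h-1\geq 1$ of its edges. Number the subtrees so that these prefixes satisfy $S_1\subseteq S_2\subseteq S_3$. The first subtree has a vertex in $S_2$, and the third has a vertex outside $S_2$. The path between these vertices avoids the second subtree, so $S_2$ cuts one more edge.
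\end{proof}

\begin{proposition}[Hardness for ABPs]\label{prop:hard}
Suppose that $\log m\ge d^5$. Then $f$ is not in the Zariski closure of
\[
  \{\ml(g): g\text{ has an ABP with at most }m^{\sqrt h/4}\text{ vertices}\}.
\]
\end{proposition}
\begin{proof}
Take an orthonormal basis $(b_\eta)_{\eta\in E}$ of $\R^e$. Place the two indices belonging to the edge $\eta$ at $b_\eta$ and $-b_\eta$. By (P1) and (P3),
\[
  \price(f)=2e\log m.
\]

Let $g$ have an ABP with $W\le m^{\sqrt h/4}$ vertices. Write its adjacency matrix, which is strictly upper triangular, as $M_0+\sum_vM_v$. Here $M_0$ is constant and $M_v$ is linear in $X_v$. The polynomial $g$ is the source--sink entry of $(I-M_0-\sum_vM_v)^{-1}$. Put $J=(I-M_0)^{-1}$. Expanding the inverse gives $\ml(g)=\sum_\pi T_\pi$, where $\pi$ ranges over the $d!$ orderings of $V$, and $T_\pi$ is the source--sink entry of
\[
  JM_{\pi(1)}JM_{\pi(2)}\cdots JM_{\pi(d)}J .
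\]

Fix $\pi$. By Lemma~\ref{lem:cut}, it has a prefix $S$ that cuts $\kappa\ge h$ edges. Splitting the matrix product after $S$ gives $T_\pi=\sum_{i=1}^WP_i\otimes Q_i$, where $P_i$ involves the indices at vertices of $S$ and $Q_i$ involves the others. Let $\sigma$ be the sum of the sites of the indices at vertices of $S$. An edge inside $S$ contributes zero, so $\|\sigma\|^2=\kappa$. The remaining sites sum to $-\sigma$. Put $\xi=\sigma/e$, and note that $0<\|\xi\|<1$.

Consider the tensor product of the following wires: one of dimension $m$ from $\xi$ to the site of each index in $S$, one of dimension $m$ from $-\xi$ to the site of each other index, and one of dimension $W$ between $\xi$ and $-\xi$. At $\xi$, apply the linear functional that takes the basis vector indexed by $(i,\beta)$ to the entry $P_i(\beta)$. At $-\xi$, do the same with the $Q_i$. The result is $T_\pi$. So by (P1) and (P2), $\price(T_\pi)$ is at most the total price of these wires.

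For a unit vector $y$ we have $\|y\mp\xi\|\le1\mp\langle y,\xi\rangle+\|\xi\|^2/2$. Hence the $2e$ wires of dimension $m$ have total length at most
\[
  2e-2\langle\sigma,\xi\rangle+e\|\xi\|^2=2e-\kappa/e.
\]
The last wire has price $(2\sqrt\kappa/e)\log W\le(\kappa/2e)\log m$, as $h\le\kappa$. Therefore
\[
  \price(T_\pi)\le2e\log m-\frac{\kappa\log m}{2e}\le\price(f)-\frac{d^4}{2}.
\]

Our set of sites $Y$ lies on the unit sphere, so $\delta(Y)\le\sqrt{2\pi e}<3\sqrt d$, where $e=d-1$ is the number of edges. By (P4),
\[
  \price(\ml(g))\le\price(f)-d^4/2+3d^{3/2}\log d\le\price(f)-1,
\]
since $d\ge4$. By (P5), this bound holds on the Zariski closure too, which therefore excludes $f$.
\end{proof}

\subsection{The generator}

Let $m_0$ be a sufficiently large absolute constant. Call a pair $(K,m)$ of positive integers \emph{admissible} if
\begin{equation}\label{eq:admissible}
  m\ge m_0\quad\text{and}\quad\log m\ge d^5,\qquad\text{where } h=(48K)^2\text{ and } d=(3^{h+1}-1)/2 .
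\end{equation}
Note that $K\le d=2^{O(K^2)}$. Fix an admissible pair and let $f=f_{h,m}$.

Since $d\le\log m$, Chebyshev's estimates give distinct primes $p_v\in(m,2m]$, one for each $v\in V$. The seed $\vz$ consists of a copy $z_v[r]$ of the block $X_v$, for every $v\in V$ and every residue $r$ modulo $p_v$. It has at most $2dm^5$ variables. For $0\le\nu<m^K$, define
\[
  y_\nu(\vz)=f\big((z_v[\nu\bmod p_v])_{v\in V}\big).
\]
Two distinct values of $\nu$ agree modulo fewer than $K$ of the primes. So this is the generator of~\cite{KI04}, with a Nisan--Wigderson design~\cite{NW94} given by Chinese remaindering.

\begin{proposition}\label{prop:gen}
For every nonempty $\Omega\subseteq\{0,\ldots,m^K-1\}$, the image of the map $(y_\nu)_{\nu\in\Omega}$ is $m^K$-hitting for $\C^\Omega$.
\end{proposition}
\begin{proof}
Let $w=m^K$ and $\Omega=\{\nu_1,\ldots,\nu_R\}$. Suppose that a nonzero $A(u_1,\ldots,u_R)\in\cD_w(\C^\Omega)$ annihilates the map. Substitute $y_{\nu_1},y_{\nu_2},\ldots$ for $u_1,u_2,\ldots$ one at a time. Let $i$ be the step at which the polynomial first becomes zero. Rename $u_i$ as $u$, and rename $z_v[\nu_i\bmod p_v]$ as $X_v$. In the polynomial obtained after $i-1$ steps, set all other variables to constants in such a way that it remains nonzero. We obtain
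\begin{equation}\label{eq:B}
  B(X,u)=A\big(g_1(X),\ldots,g_{i-1}(X),u,\gamma_{i+1},\ldots,\gamma_R\big),
\end{equation}
with $B\neq0$ and $B(X,f(X))=0$. Each $g_j$ is a multilinear form in fewer than $K$ blocks, possibly a constant. So it has an ABP of size at most $Km^{4K}$.

Write $B=(u-f)^\mu Q$, with $\mu\ge1$ and $Q(X,f(X))\ne0$. Choose a point $X^0$ at which $q=Q(X^0,f(X^0))$ is nonzero. Define
\begin{align}
  F(X,u)&=u-\frac{1}{\mu!\,q}\,(\partial_u^{\mu-1}B)\big(X^0+X,\ f(X^0)+u\big),\label{eq:F}\\
  g(X)&=\sum_{r=1}^{2d-1}\frac1r\,[u^{r-1}]F(X,u)^r.\label{eq:g}
\end{align}

\begin{claim}\label{cl:root}
$\ml(g)=f$.
\end{claim}
\begin{proof}
We have $\partial_u^{\mu-1}B\equiv\mu!\,(u-f)Q$ modulo $(u-f)^2$. It follows that $F(0,0)=\partial_uF(0,0)=0$, and that $\varphi(X)=f(X^0+X)-f(X^0)$ satisfies $\varphi=F(X,\varphi)$. Lemma~\ref{lem:lagrange} gives $\ml(g)=\ml(\varphi)$. Finally $\ml(\varphi)=f$, since $f$ is linear in each block.
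\end{proof}

Now freeze $i$, the $g_j$, the $\gamma_j$, and $\mu$, $q$, $X^0$. For \emph{any} polynomial $A'$ of degree at most $w$, the formulas \eqref{eq:B}--\eqref{eq:g} with $A'$ in place of $A$ define polynomials $B'$, $F'$ and $g'$. The map $\Lambda:A'\mapsto\ml(g')$ is a polynomial map between finite-dimensional spaces.

\begin{claim}\label{cl:size}
If $A'$ is a $w\times w$ determinant of affine forms, then $g'$ has an ABP with at most $m^{12K}$ vertices.
\end{claim}
\begin{proof}
The polynomial $A'$ has an ABP with $O(w^4)$ edges, each labelled by an affine form in at most $w$ variables. So $B'$ has an ABP of size $O(w^5\cdot Km^{4K})=O(Km^{9K})$. As $\deg_uB'\le w$, interpolation expresses $\partial_u^{\mu-1}B'$ as a linear combination of the polynomials $B'(X,u+j)$ for $0\le j\le w$. Thus $F'$ has an ABP of size $O(Km^{10K})$.

Taking the $r$-th power costs a factor of $O(d)$. Extracting a coefficient in $u$ by interpolation costs a factor of $O(dw)$. Summing over $r$ costs a factor of $O(d)$. The total size is $O(Kd^3m^{11K})$. This is less than $m^{12K}$, because $K\le d\le\log m$ and $m\ge m_0$.
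\end{proof}

The polynomial $A$ lies in the closure of the set of such determinants. Hence $f=\Lambda(A)$ lies in the closure of their images under $\Lambda$. Since $12K=\sqrt h/4$, this contradicts Proposition~\ref{prop:hard}.
\end{proof}

\subsection{Completing the proof}

Let $\zeta_v$ be a primitive $p_v$-th root of unity. From now on we use as seeds the Fourier coefficients $z_{v,j}$ of the tables, defined by $z_v[r]=\sum_{j<p_v}\zeta_v^{jr}z_{v,j}$. Each $z_{v,j}$ is again a copy of the block $X_v$. This change of variables is invertible, so it preserves the image of the generator. We now have
\begin{equation}\label{eq:fourier}
  y_\nu(\vz)=f\Big(\Big(\sum_{j<p_v}\zeta_v^{j\nu}\,z_{v,j}\Big)_{v\in V}\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ann}]
Let $m=\lfloor n^{1/6}\rfloor$, and let $K$ be the largest integer for which $(K,m)$ is admissible. Then $K=\Theta(\sqrt{\log\log n})$, so $m^K\ge n^{c'\sqrt{\log\log n}}$ for a suitable $c'$. Take $H=(y_0,\ldots,y_{N-1})$. It depends on at most $2dm^5\le n$ variables and has degree $d\le\log n$. By \eqref{eq:fourier}, it is encoded by the polynomial $f((\sum_j\theta_v^jz_{v,j})_v)$, in which $\theta_v$ is to be set to $\zeta_v^\nu$. This polynomial has degree and circuit size $O(dm^5)\le n$. Proposition~\ref{prop:gen} gives the lower bound.
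\end{proof}

\section{Succinct Hitting Sets from the Generator}\label{sec:succinct}

\subsection{Bounded individual degree}

Let $\cB_{n,\ell}$ be the space of $n$-variate polynomials of degree less than $\ell$ in each variable. Evaluation identifies it with the space of all functions on the grid $\{0,\ldots,\ell-1\}^n$. We first cut one axis of this grid into intervals.

\begin{lemma}[Shrinking intervals]\label{lem:intervals}
For $\ell\ge1$ and $d\ge2$, there is a partition of $\{0,\ldots,\ell-1\}$ into nonempty intervals $I_1,\ldots,I_T$, with $T\le1+d\ln\ell$, such that
\begin{equation}\label{eq:budget}
  |I_1|+\cdots+|I_{t-1}|+d\,(|I_t|-1)\le\ell-1\qquad\text{for all }t\in[T].
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $r_t\geq 1$ points remain after $I_1,\ldots,I_{t-1}$ have been chosen. Let $I_t$ consist of the next $\lceil r_t/d\rceil$ points. Then $d(|I_t|-1)\le r_t-1$, which is \eqref{eq:budget}. Also $1\le r_T\le(1-1/d)^{T-1}\ell$, which gives the bound on $T$.
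\end{proof}

\begin{proposition}\label{prop:box}
Let $(K,m)$ be admissible, with $h,d$ as in \eqref{eq:admissible}, and suppose that $\ell^n\le m^K$. There is a polynomial $G(\vx,\vz)$, of degree at most $d$ in $\vz$, whose specialisations $G(\vx,\va)$ lie in $\cB_{n,\ell}$ and form an $m^K$-hitting set for $\cB_{n,\ell}$. It has a circuit of depth $O(h)$ and size
\[
  (1+d\ln\ell)^n\cdot O(dm^5n\ell).
\]
\end{proposition}
\begin{proof}
Take the intervals from Lemma~\ref{lem:intervals}. The \emph{cells} $I_{\vt}=I_{t_1}\times\cdots\times I_{t_n}$, for $\vt\in[T]^n$, partition the grid. Number the grid points by $\nu(\omega)=\sum_i\ell^{i-1}\omega_i$. These numbers are distinct and less than $m^K$.

\paragraph{One polynomial for each cell.}
Fix $\vt$. For $v\in V$, $j<p_v$ and $i\in[n]$, let $\psi_{v,j,i}$ be the univariate polynomial of degree less than $|I_{t_i}|$ such that
\[
  \psi_{v,j,i}(a)=\zeta_v^{\,j\ell^{i-1}a}\qquad\text{for all }a\in I_{t_i}.
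\]
Using a separate seed $\vz^{\vt}$ for this cell, define
\[
  C_{\vt}(\vx)=\prod_{i=1}^n\ \prod_{a\in I_1\cup\cdots\cup I_{t_i-1}}(x_i-a),
  \qquad
  G_{\vt}=C_{\vt}(\vx)\cdot f\Big(\Big(\sum_{j<p_v}z^{\vt}_{v,j}\prod_{i=1}^n\psi_{v,j,i}(x_i)\Big)_{v\in V}\Big).
\]
This polynomial has three properties.
\begin{enumerate}
\item[(a)] Its degree in each $x_i$ is at most $\ell-1$, by \eqref{eq:budget}.
\item[(b)] It vanishes on the cell $I_{\vt'}$ whenever $t'_i<t_i$ for some $i$, because $C_{\vt}$ does.
\item[(c)] At a point $\omega\in I_{\vt}$ it equals $C_{\vt}(\omega)\cdot y_{\nu(\omega)}(\vz^{\vt})$, by \eqref{eq:fourier}. Moreover $C_{\vt}(\omega)\ne0$.
\end{enumerate}
We set $G=\sum_{\vt}G_{\vt}$.

\paragraph{The hitting property.}
List $[T]^n$ in decreasing lexicographic order as $\vt^1,\ldots,\vt^R$. Let $U_r\subseteq\cB_{n,\ell}$ consist of the polynomials that vanish at all grid points outside $I_{\vt^1}\cup\cdots\cup I_{\vt^r}$. Then $U_0=0$ and $U_R=\cB_{n,\ell}$. Evaluation on $I_{\vt^r}$ identifies $U_r/U_{r-1}$ with $\C^{I_{\vt^r}}$.

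Let $\cH_r$ be the set of specialisations of $G_{\vt^r}$. Any tuple listed after $\vt^r$ is smaller than it in some coordinate, so (a) and (b) give $\cH_r\subseteq U_r$. By (c), the image of $\cH_r$ in $U_r/U_{r-1}$ is the image of $(y_{\nu(\omega)})_{\omega\in I_{\vt^r}}$, up to an invertible scaling of the coordinates. It is $m^K$-hitting by Proposition~\ref{prop:gen}. As the seeds are disjoint, the specialisations of $G$ form the sumset $\cH_1+\cdots+\cH_R$. This set is $m^K$-hitting by Lemma~\ref{lem:ops}(2).

\paragraph{The circuit.}
Fix a cell, and write each univariate polynomial as a product of linear factors. The at most $2dm$ products $\prod_i\psi_{v,j,i}(x_i)$, together with $C_{\vt}$, then need $O(dmn\ell)$ wires and constant depth. The inputs to $f$ need $O(dm^5)$ further wires. The polynomial $f$ needs $O(dm^4)$ wires and depth $O(h)$. Summing over the $T^n$ cells gives the stated bound.
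\end{proof}

\subsection{Bounded total degree}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put
\[
  \ell=\lfloor D/n\rfloor,\qquad K=10k,\qquad m=\lceil s^{1/10}\rceil,
\]
and let $h,d$ be as in \eqref{eq:admissible}. Then $h=O(k^2)$ and $\log d=O(k^2)$.

\paragraph{Parameters.}
The hypothesis on $k$ gives $\log N\ge2^{k^2/c^2}$. Hence
\[
  \log m\ge\frac{\log N}{10k}\ge\frac{2^{k^2/c^2}}{10k},
\]
and $(K,m)$ is admissible if $c$ is small enough. Next,
\[
  \ell^n\le(D/n)^n\le N\le s^k\le m^K,
\]
so Proposition~\ref{prop:box} applies. Let $G$ be the polynomial it provides.

The hypothesis also gives $k=O(c\,(\log\ell)^{1/3})$, and $\ell$ is large if $c$ is small. So for small $c$,
\[
  4k\log\big(8(1+d\ln\ell)\big)=O(k^3+k\log\log\ell)\le\log\ell .
\]
Consequently
\begin{equation}\label{eq:overhead}
  8^n(1+d\ln\ell)^n\le\ell^{n/(4k)}\le N^{1/(4k)}\le s^{1/4}.
\end{equation}

\paragraph{Construction.}
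Let $\Gamma$ be the set of tuples $\beta$ of $n$ nonnegative integers with $\ell\sum_i\beta_i\le D$. As $D/\ell\le2n$, we have $|\Gamma|\le\binom{3n}{n}\le8^n$. Let $\tau$ be the linear map that deletes all monomials of degree greater than $D$ in $\vx$. Using a separate seed $\vz^\beta$ for each $\beta$, define
\[
  \cG=\tau\Big(\sum_{\beta\in\Gamma}\vx^{\ell\beta}\,G(\vx,\vz^\beta)\Big).
\]
Then $\deg_{\vx}\cG\le D$ and $\deg_{\vz}\cG\le d\le s$.

Dividing exponents by $\ell$ with remainder shows that every monomial of degree at most $D$ lies in $\vx^{\ell\beta}\cB_{n,\ell}$ for some $\beta\in\Gamma$. So the spaces $\tau(\vx^{\ell\beta}\cB_{n,\ell})$ sum to $\cP_{n,D}$. By parts (1) and (3) of Lemma~\ref{lem:ops}, the specialisations of $\cG$ are $m^K$-hitting for $\cP_{n,D}$. Since $m^K\ge s^k$, this proves the second assertion of the theorem.

\paragraph{Size and depth.}
Let $P$ denote the polynomial to which $\tau$ is applied. Its degree in $\vx$ is at most $D+n\ell\le2D$. By interpolation, $\tau(P)$ is a linear combination of the polynomials $P(j\vx,\vz)$ for $0\le j\le2D$. Thus $\cG$ has a circuit of depth $O(k^2)$ and size at most
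\[
  (2D+1)\cdot8^n(1+d\ln\ell)^n\cdot O(dm^5D)=O(s^{3/4}\log s)\cdot D^2 .
\]
Here we used \eqref{eq:overhead}, $m^5\le32\sqrt s$ and $d\le\log m$. For small $c$, the number $s$ exceeds any given absolute constant, so the size is at most $sD^2$.
\end{proof}

\subsection{Consequences for natural proofs}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
Let $k$ be the largest integer allowed by Theorem~\ref{thm:main}. Then $k\to\infty$. Also $D=N^{o(1)}$, because
\[
  \frac{\log D}{\log N}\le\frac{\log n+\log(D/n)}{n\log(D/n)}\longrightarrow0 .
\]
Taking $s=N^{1/\sqrt k}$ shows that circuits of size $sD^2=N^{o(1)}$ hit all determinants of size $N^{\sqrt k}$. For $D=n^2$ we have $k=\Theta((\log n)^{1/3})$, and taking $s=N^{\varepsilon/2}$ gives the second statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
We have $D\le N\le D^{2n}$. For large $D$, the value $k=\lfloor c\sqrt{\log\log D}\rfloor$ is allowed by Theorem~\ref{thm:main}, and $k/n\to\infty$. So we may take $s=D\ge N^{1/k}$. Every equation for circuits of size $D^3$ then has $\dc(A)>D^k\ge N^{k/(2n)}=N^{\omega(1)}$.
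\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
Let $r$ be the minimum in the statement. We may assume $r\ge1$. Some $r\times r$ minor $A$ of $M$ is a nonzero polynomial on $\cP_{n,D}$. It has an ABP of size $O(r^4w)=O(s^{5k/6})$. Since $s^k\ge N$ is large, $\dc(A)\le s^k$. By Theorem~\ref{thm:main}, $A$ is nonzero at some polynomial of circuit size at most $sD^2$.
\end{proof}

\begin{thebibliography}{BKRRSS25}

\bibitem[And25]{A25}
R.~Andrews. Algebraic pseudorandomness in $\mathsf{VNC}^0$. arXiv:2505.10675, 2025.

\bibitem[AF22]{AF22}
R.~Andrews and M.~A. Forbes. Ideals, determinants, and straightening: proving and using lower bounds for polynomial ideals. In \emph{STOC}, 2022. arXiv:2112.00792.

\bibitem[BKRRSS25]{BKRRSS25}
S.~Bhattacharjee, M.~Kumar, S.~Rai, V.~Ramanathan, R.~Saptharishi and S.~Saraf. Closure under factoring from a result of Furstenberg. Preprint, 2025.

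\bibitem[CT23]{CT23}
P.~Chatterjee and A.~Tengse. Lower bounds from succinct hitting sets. arXiv preprint, first version September 2023.

\bibitem[Cla26]{Cla26}
Claude (Anthropic). $\VP\neq\VNP$ over every field. Preprint, 2026.

\bibitem[EGOW18]{EGOW18}
K.~Efremenko, A.~Garg, R.~Oliveira and A.~Wigderson. Barriers for rank methods in arithmetic complexity. In \emph{ITCS}, 2018.

\bibitem[FSV18]{FSV18}
M.~A. Forbes, A.~Shpilka and B.~L. Volk. Succinct hitting sets and barriers to proving lower bounds for algebraic circuits. \emph{Theory of Computing}, 14, 2018.

\bibitem[GKSS17]{GKSS17}
J.~A. Grochow, M.~Kumar, M.~Saks and S.~Saraf. Towards an algebraic natural proofs barrier via polynomial identity testing. arXiv:1701.01717, 2017.

\bibitem[KI04]{KI04}
V.~Kabanets and R.~Impagliazzo. Derandomizing polynomial identity tests means proving circuit lower bounds. \emph{Computational Complexity}, 13:1--46, 2004.

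\bibitem[KRST22]{KRST22}
M.~Kumar, C.~Ramya, R.~Saptharishi and A.~Tengse. If VNP is hard, then so are equations for it. In \emph{STACS}, 2022.

\bibitem[LSTU26]{LSTU26}
B.~Loff, S.~Sherif, N.~Talebanfard and F.~Ugazio. The Switching Lemma shows what the Switching Lemma cannot prove: an unconditional natural-proofs barrier. arXiv:2606.12631, 2026.

\bibitem[MV97]{MV97}
M.~Mahajan and V.~Vinay. A combinatorial algorithm for the determinant. In \emph{SODA}, 1997.

\bibitem[NW94]{NW94}
N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{Journal of Computer and System Sciences}, 49:149--167, 1994.

\bibitem[OAI26]{OAI26}
OpenAI. Circuit lower bounds for Hamiltonian cycle and the permanent. Preprint, November 2026.

\bibitem[Raz26]{Raz26}
R.~Raz. Exponential lower bounds for non-commutative circuits. arXiv:2612.06725, 2026.

\bibitem[RR97]{RR97}
A.~A. Razborov and S.~Rudich. Natural proofs. \emph{Journal of Computer and System Sciences}, 55:24--35, 1997.

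\bibitem[ST21]{ST21}
A.~Sinhababu and T.~Thierauf. Factorization of polynomials given by arithmetic branching programs. \emph{Computational Complexity}, 30, 2021.

\bibitem[Val79]{V79}
L.~G. Valiant. Completeness classes in algebra. In \emph{STOC}, 1979.

\bibitem[VSBR83]{VSBR83}
L.~G. Valiant, S.~Skyum, S.~Berkowitz and C.~Rackoff. Fast parallel computation of polynomials using few processors. \emph{SIAM Journal on Computing}, 12:641--644, 1983.

\end{thebibliography}

\end{document}
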